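\documentclass{amsart}
\usepackage{amssymb}
\title{Scalar curvature and volume of conformally flat manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\R}{\boldsymbol{R}}
\newcommand{\C}{\boldsymbol{C}}
\newcommand{\Lor}{\boldsymbol{L}}
\newcommand{\V}{\mathcal V}
\newcommand{\Z}{\mathcal Z}
\newcommand{\inner}[2]{\left\langle{#1},{#2}\right\rangle}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

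\begin{abstract}
Schoen conjectured that, on a closed hyperbolic manifold, a metric whose
scalar curvature is at least the hyperbolic one has at least the
hyperbolic volume. Regarding conformally flat manifolds as hypersurfaces
in the lightcone, we prove the following:
\begin{itemize}
 \item Schoen's conjecture, with its rigidity statement, holds for all
   conformally flat metrics in every even dimension,
 \item Gromov's conjectured bound of the simplicial volume by the scalar
   curvature holds for all closed conformally flat manifolds of
   dimension $n\ge3$,
 \item Schoen's inequality holds up to the factor $0.45$ in every
   dimension $n\ge 3$ when the developing map is injective.
\end{itemize}
The first assertion comes from a sharp bound of the middle $L^2$-Betti
number in terms of the Schouten tensor.
\end{abstract}
\maketitle

\section{Introduction}
For $n\ge3$, every simply connected conformally flat $n$-manifold is
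isometric to an immersed hypersurface of the upper lightcone $Q^{n+1}_+$
in Lorentz-Minkowski space $\Lor^{n+2}$ (Brinkmann \cite{Br},
Asperti-Dajczer \cite{AD}). Following Izumiya \cite{I} and
Espinar-G\'alvez-Mira \cite{EGM}, Liu, Umehara and Yamada \cite{LUY}
studied this hypersurface together with its dual, and with the frontal
that the two define in hyperbolic space $H^{n+1}$. They derived Kuiper's
theorem from this picture, and showed that it fails once singular points
are allowed. We use the same picture to relate the curvature of a
regular conformally flat metric to the topology when the fundamental
group is large.

For surfaces this relation is the Gauss-Bonnet formula. Two conjectures
describe its counterpart in higher dimensions. Schoen \cite{S}
conjectured that a metric $g$ with scalar curvature $S\ge-n(n-1)$ on a
closed hyperbolic $n$-manifold $X$ satisfies $\Vol(g)\ge\Vol(X)$.
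Gromov \cite{G2} conjectured that the same curvature bound on any closed
manifold $M$ implies $\|M\|\le C_n\Vol(g)$, where $\|M\|$ is the
simplicial volume.

For $n=3$ both follow from Perelman's work (see \cite{AST}). Under a
lower bound of the Ricci curvature they are theorems of
Besson-Courtois-Gallot \cite{BCG2} and Gromov \cite{G1}, respectively.
Schoen's conjecture holds near the hyperbolic metric \cite{BCG1}. For
conformally flat metrics with $n=4$ it follows from the Gauss-Bonnet
formula, but for $n\ge6$ the Gauss-Bonnet integrand is not controlled by
the scalar curvature. To our knowledge the conformally flat case was not
known in any dimension $n\ge5$. This case is far from empty: bending
gives large families of conformally flat structures on hyperbolic
manifolds in all dimensions \cite{JM}.

In this paper we prove Schoen's conjecture for conformally flat metrics
in all even dimensions $n=2k$. No assumption is made on the developing
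map or on the holonomy. The hypersurface and its dual split a sequence of
flat bundles of growing rank. Their middle cohomology is governed by the
solutions of a first order system, which become holomorphic functions
after rescaling, so that they can be counted sharply. A theorem of
Boschheidgen and Jaikin-Zapirain \cite{BJ} then turns the count into a
bound of the $k$-th $L^2$-Betti number. The reduction to a first order
system is a piece of the Bernstein-Gelfand-Gelfand construction (cf.\
\cite{CSS}). The count is modelled on Demailly's holomorphic Morse
inequalities \cite{De}, in the local form of Berman \cite{Be}.

We also prove Gromov's conjecture for conformally flat manifolds of all
dimensions, by a variant of the index formula of Connes and Moscovici
\cite{CM}. Ma and Yu \cite{MY} earlier used index theory to bound
simplicial norms, assuming a lower bound of the injectivity radius of the
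universal cover. Finally, we use the frontal in $H^{n+1}$ to get an
explicit constant when the developing map is injective. We do not obtain
the sharp constant in odd dimensions.

\section{The volume inequalities}
Unless stated otherwise, $(M,g)$ is a closed, connected, oriented,
conformally flat Riemannian manifold of dimension $n\ge3$, and $\tilde M$
is its universal cover. The {\em Schouten tensor} is
\[
  A:=\frac1{n-2}\left(\Ric-\frac{S}{2(n-1)}g\right),
\]
and $\hat A$ is the corresponding endomorphism. Its trace is
$S/(2(n-1))$. The sectional curvature of the plane spanned by orthonormal
vectors $u,v$ is $A(u,u)+A(v,v)$. We write $a^-:=\max(-a,0)$ and set
\[
  \V(g):=\int_M\left(\frac{S^-}{n(n-1)}\right)^{n/2}dv_g .
\]
This number is scale invariant, and $\V(g)\le\Vol(g)$ if $S\ge-n(n-1)$.

\begin{fact}[\cite{Br}, \cite{AD}, \cite{LUY}]
There are an isometric immersion $x:\tilde M\to Q^{n+1}_+$ and a null
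vector valued map $y:\tilde M\to\Lor^{n+2}$, its {\em dual}, such that
$\inner xy=1$, $\inner{dx}y=0$ and
\begin{equation}\label{eq:str}
   dy=dx\circ\hat A,\qquad \nabla^2x=-A\,x-g\,y .
\end{equation}
They are unique up to a Lorentz transformation, hence equivariant under a
homomorphism $\rho:\pi_1(M)\to SO_0(n+1,1)$.
\end{fact}
We call $\rho$ the {\em holonomy}. The projection of $x$ to $S^n$, which
is the Gauss map $G_+$ of \cite{LUY}, is the {\em developing map}.

\begin{defi}
A connected regular covering $\hat M\to M$ is {\em developable} if its
deck group $G$ is residually finite and $\rho$ factors through $G$. We
denote by $b^{(2)}_k(\hat M)$ its $k$-th $L^2$-Betti number with respect
to $G$ (see \cite{Lu}).
\end{defi}

\begin{ex}
The covering associated with $\Ker\rho$ is always developable, since
finitely generated linear groups are residually finite. If $\pi_1(M)$ is
residually finite, then $\tilde M$ is developable.
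\end{ex}

Suppose $n=2k$. Let $\mathcal J_p$ be the space of orthogonal complex
structures on $T_pM$, with its invariant probability measure $dJ$. For
$J\in\mathcal J_p$, let $a_1(J),\dots,a_k(J)$ be the eigenvalues of the
Hermitian form
\[
  A_J(v):=\tfrac12\bigl(A(v,v)+A(Jv,Jv)\bigr),
\]
and set
\[
  \delta_g(p):=\int_{\mathcal J_p}\ \prod_{i=1}^k 2a_i(J)^-\,dJ .
\]
Our main result is the following, where $|S^n|$ is the volume of the unit
sphere:

\begin{thm}\label{thm:main}
Let $n=2k\ge4$, and let $\hat M\to M$ be a developable covering. Then
\begin{equation}\label{eq:main}
  \frac{|S^n|}{2}\,b_k^{(2)}(\hat M)\le\int_M\delta_g\,dv_g\le\V(g).
\end{equation}
If the two outer terms are equal and positive, then $g$ has constant
negative sectional curvature.
\end{thm}

\begin{cor}\label{cor:schoen}
Let $X$ be a closed hyperbolic manifold of even dimension $n\ge4$, and
let $g$ be a conformally flat metric on a closed manifold $M$ homotopy
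equivalent to $X$. Then $\V(g)\ge\Vol(X)$. In particular,
\[
   S\ge-n(n-1)\quad\Longrightarrow\quad \Vol(g)\ge\Vol(X),
\]
and equality holds here only if $(M,g)$ is isometric to $X$.
\end{cor}

\begin{cor}\label{cor:sum}
Let $n\ge4$ be even and $M=X_1\#\cdots\#X_r\#N$, where the $X_i$ are
closed hyperbolic manifolds and $N$ is any closed manifold, all oriented.
Then every conformally flat metric on $M$ satisfies
$\V(g)\ge\sum_i\Vol(X_i)$.
\end{cor}

These assertions are proved in Section~\ref{sec:count}. The next two hold
in all dimensions $n\ge3$, and are proved in Sections~\ref{sec:simp}
and~\ref{sec:frontal}, respectively.

\begin{thm}\label{thm:gromov}
There is a constant $C_n$, depending only on $n$, such that every closed
conformally flat $(M,g)$ satisfies $\|M\|\le C_n\V(g)$.
\end{thm}

\begin{thm}\label{thm:frontal}
Suppose that the developing map is injective and $S\ge-n(n-1)$. If $M$
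has a map of degree $d$ to a closed oriented hyperbolic $n$-manifold $X$,
then
\[
  \Vol(g)\ge\theta_n\,|d|\Vol(X),\qquad
  \theta_n:=\left(\frac{(n+1)(n-1)^2}{n^3}\right)^{n/2}>0.45 .
\]
\end{thm}

\begin{rmk}
Singular points cannot be allowed in Corollary~\ref{cor:schoen} or
Theorem~\ref{thm:gromov}. Indeed, a generic map $X\to S^n$ pulls the
round metric back to an admissible GCF-structure on $X$ in the sense of
\cite{LUY}, and $S=n(n-1)$ on its regular set.
\end{rmk}

\section{Flat bundles along the hypersurface}
In this section and the next, $n=2k\ge4$. The pair $(x,y)$ splits the flat
bundle with fiber $\Lor^{n+2}$ and holonomy $\rho$ as
$\R x\oplus TM\oplus\R y$. For a tangent vector $v$, define an element
$P(v)$ of the Lorentz algebra by
\[
  P(v)x=v,\qquad P(v)u=-\inner uv y\quad(u\in TM),\qquad P(v)y=0,
\]
and define $Q(v)$ by exchanging $x$ and $y$. By \eqref{eq:str}, the flat
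connection is $\nabla_v+P(v)+Q(\hat Av)$.

Fix an integer $m\ge1$. Let $E$ be either of the two irreducible modules
of $SO(n+2,\C)$ with highest weight $(m,\dots,m,\pm m)$. Its dual $E^*$
is again one of these. The element $H$ with $Hx=x$, $Hy=-y$, $H|_{TM}=0$
has eigenspaces $E^{-m},\dots,E^m$ in $E$. We use the same letters for
the flat bundle on $M$ and for its summands. The twisted exterior
derivative is
\[
  d^E=\partial+d^\nabla+\partial_A,\qquad
  \partial:=\sum_i e^i\wedge P(e_i),\quad
  \partial_A:=\sum_i e^i\wedge Q(\hat Ae_i),
\]
where $(e_i)$ is an orthonormal frame with coframe $(e^i)$. The three
terms map $E^j$-valued forms to forms with values in $E^{j-1}$, $E^j$ and
$E^{j+1}$. The operator $\partial$ is the Lie algebra cohomology
differential of the abelian algebra spanned by the $P(v)$. We write
$\Lambda^k$ for the complex $k$-covectors.

\begin{fact}[Kostant \cite{Ko}]\label{fact:kostant}
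The cohomology of $\partial$ in degree $k$ is the sum of two irreducible
$SO(n)$-modules, with highest weights $(m+1,\dots,m+1,\pm(m+1))$. One
lies in $\Lambda^k\otimes E^m$ and the other in
$\Lambda^k\otimes E^{-m}$.
\end{fact}
To read this off from Kostant's theorem, let the first coordinate be the
weight of $y$, and let $\varrho=(k,\dots,1,0)$. Adding $\varrho$ to the
highest weight gives $(m+k,\dots,m+1,\pm m)$. The two relevant Weyl group
elements of length $k$ send this to
\[
  (\pm m;\,m+k,\dots,m+2,m+1),\qquad(\mp m;\,m+k,\dots,m+2,-m-1).
\]
Now subtract $\varrho$, and note that $\Lambda^k$ contributes $-k$ to the
first coordinate.

Since $E^{m+1}=0$, the space
\[
   W:=\Ker\partial\cap(\Lambda^k\otimes E^m)
\]
is one of the two modules. The weights of $\Lambda^k$ and of $E^m$ have
entries bounded by $1$ and by $m$. So $W$ is the Cartan product of $E^m$
with one of the two eigenspaces $U\subset\Lambda^k$ of the Hodge star.
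Concretely, fix an $SO(n)$-invariant inner product on $E^m$. For each $J$
in one of the two components of $\mathcal J_p$, the unit $(k,0)$-form
$\omega_J$ is a highest weight vector of $U$. The module $E^m$ has a unit
highest weight vector $e_J$ of $m$ times its weight, and
$v_J:=\omega_J\otimes e_J$ generates $W$.

\begin{defi}
An {\em extremal form} is a $k$-form $\alpha$ with values in $E^m$ such
that $d^E\alpha=0$. Equivalently, it is a section of $W$ with
$d^\nabla\alpha=0$. We denote by $\Z(M,E)$ the space of extremal forms.
\end{defi}
The subbundle $E^m$ depends only on the line $\R x$, because the $Q(v)$
annihilate it. So this notion is conformally invariant.

The symbol of $d^E$ on sections of $W$ is injective. In fact, if
$\beta\in U$ and $\xi\wedge\beta=0$ for a real covector $\xi\ne0$, then
the interior product of $\xi$ with $\beta$ also vanishes, and so
$\beta=0$. In particular $\Z(M,E)$ has finite dimension.

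\begin{lem}\label{lem:bgg}
$\dim H^k(M;E)\le\dim\Z(M,E)+\dim\Z(M,E^*)$.
\end{lem}

\begin{proof}
Let $\alpha$ be a closed $E$-valued $k$-form such that
$\int_M\alpha\wedge\beta=0$ for all $\beta\in\Z(M,E^*)$. It suffices to
show that $\alpha$ is cohomologous to an extremal form.

Let $W'\subset\Lambda^k\otimes(E^*)^m$ be the analogue of $W$ for $E^*$,
and let $T$ be the restriction of $d^{E^*}$ to sections of $W'$. The
functional $\beta\mapsto\int\alpha\wedge\beta$ vanishes on $\Ker T$, and
$T^*T$ is elliptic. So this functional equals
$\beta\mapsto\int\eta\wedge T\beta$ for a smooth $E$-valued $(k-1)$-form
$\eta$. Subtracting $\pm d^E\eta$ from $\alpha$, we may assume that
$\alpha\wedge W'=0$ at every point.

The space $(E^*)^m$ is dual to $E^{-m}$, and the operators $\partial$ of
$E$ and $E^*$ are transposes of each other up to sign. Therefore the
$E^{-m}$-component of $\alpha$ lies in the image of $\partial$.

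Now suppose that $\alpha$ takes values in $E^j\oplus\dots\oplus E^m$ with
$j<m$, and let $\alpha^j$ be its $E^j$-component. We claim that
$\alpha^j=\partial\eta'$ for an $E^{j+1}$-valued form $\eta'$. For $j=-m$
this was just shown. For $j>-m$, the equation $d^E\alpha=0$ gives
$\partial\alpha^j=0$, and Fact~\ref{fact:kostant} applies. Then
$\alpha-d^E\eta'$ takes values in $E^{j+1}\oplus\dots\oplus E^m$. After
$2m$ such steps we reach an extremal form.
\end{proof}

\section{The number of extremal forms}\label{sec:count}
We first write extremal forms in flat coordinates. Fix $p\in M$, and let
$x_0$, $y_0$ be the values of $x$, $y$ at a lift of $p$. Near $p$ there
are unique coordinates $u\in T_pM$ and a positive function $w$ such that
\[
  x=\frac1w\left(x_0+u-\frac{|u|^2}2y_0\right).
\]
Then $g=w^{-2}|du|^2$ and $1/w=\inner x{y_0}$, so \eqref{eq:str} yields
\begin{equation}\label{eq:w}
   w=1+\tfrac12A_p(u,u)+O(|u|^3).
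\end{equation}
By compactness, there is an $r>0$ such that $B_p:=\{|u|<r\}$ embeds in
$M$ for all $p$, and \eqref{eq:w} holds uniformly in $p$.

By conformal invariance, an extremal form on $B_p$ can be computed with
the flat metric $|du|^2$, whose immersion into the lightcone is $wx$. It
is thus a function $\alpha$ with values in the fixed vector space $W$,
which is closed as an $E^m$-valued form. A closed form with values in $U$
is coclosed, so $\alpha$ is a harmonic function.

The frames adapted to $wx$ and to $x$ differ by an element of the
stabilizer of the line $\R x$, which acts on $E^m$ by the scalar $w^m$.
Since the $L^2$-norm of $k$-forms is conformally invariant, we get
\begin{equation}\label{eq:norm}
   \int_{B_p}|\alpha|_g^2\,dv_g=\int_{|u|<r}|\alpha|^2w^{2m}\,du .
\end{equation}
In the next lemma, $\bar\partial_J$ and $\partial_J$ are the
Cauchy-Riemann operators of the constant complex structure $J$.

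\begin{lem}\label{lem:hol}
The function $F:=\inner\alpha{v_J}$ satisfies
$|\bar\partial_JF|\le Cm^{-1/2}|\nabla\alpha|$, where $C$ depends only on
$n$.
\end{lem}

\begin{proof}
The $U$-valued form $\beta:=\inner\alpha{e_J}$ is closed, and its
$(k,0)$-part is $F\omega_J$. Let $\beta'$ be its $(k-1,1)$-part. The
$(k,1)$-part of $d\beta=0$ reads
$\bar\partial_JF\wedge\omega_J=-\partial_J\beta'$. So it suffices to show
that $|\beta'|^2\le|\alpha|^2/(m+1)$ for every vector $\alpha\in W$, and
to apply this to the derivatives of $\alpha$.

Let $\mathfrak n\subset\mathfrak{so}(n,\C)$ be the abelian subalgebra
which maps $(1,0)$-forms to $(0,1)$-forms and annihilates the latter. We
regard $J$ as an element of $\mathfrak{so}(n)$. Its extreme eigenspace in
$W$ is $\C v_J$, and the next one is $\mathfrak n\,v_J$. Write the
component of $\alpha$ in the latter as
\[
   Yv_J=Y\omega_J\otimes e_J+\omega_J\otimes Ye_J
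   \qquad(Y\in\mathfrak n).
\]
Then $\beta'=Y\omega_J$. For a unit highest weight vector $e$ we have
$|Ye|^2=\inner{[Y^*,Y]e}e$, which is linear in the highest weight. Hence
$|Ye_J|^2=m|Y\omega_J|^2$, and
$(m+1)|\beta'|^2=|Yv_J|^2\le|\alpha|^2$.
\end{proof}

The key estimate is the following:
\begin{prop}\label{prop:local}
For each $\epsilon>0$ there is an $m_0$ such that
\[
  |\inner{\alpha(p)}{v_J}|^2\le
  m^k\left(\pi^{-k}\prod_{i=1}^ka_i(J)^-+\epsilon\right)
  \int_{B_p}|\alpha|_g^2\,dv_g
\]
for all $m\ge m_0$, all $p$ and $J$, and all extremal forms $\alpha$ on
$B_p$.
\end{prop}

\begin{proof}
Suppose that this fails along a sequence $m\to\infty$, for $p_m$, $J_m$
and forms $\alpha_m$ of $L^2$-norm $1$. Identify $(T_{p_m}M,J_m)$
unitarily with $(\C^k,J)$. Passing to a subsequence, we may assume that
the forms $A_{p_m}$ converge to a real quadratic form $A$ on $\C^k$. Set
\[
  \tilde\alpha_m(z):=m^{-k/2}\alpha_m(z/\sqrt m),\qquad
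  F_m:=\inner{\tilde\alpha_m}{v_J}.
\]
By \eqref{eq:w}, the weights $w(z/\sqrt m)^{2m}$ converge to $e^{A(z,z)}$
locally uniformly. By \eqref{eq:norm}, the harmonic functions
$\tilde\alpha_m$ are then bounded in $L^2$ on each ball. So
$|\tilde\alpha_m|$ and $|\nabla\tilde\alpha_m|$ are locally bounded,
since the interior estimates for harmonic functions do not depend on the
dimension of the target.

A subsequence of $F_m$ thus converges, locally with all derivatives, to a
function $F$. It is entire by Lemma~\ref{lem:hol}, and
\[
   \int_{\C^k}|F|^2e^{A(z,z)}\,dz\le1 .
\]
Write $A(z,z)=A_J(z)+\operatorname{Re}q(z)$, where $q$ is a holomorphic
quadratic polynomial. The weight $e^{A_J}$ is invariant under
$z\mapsto e^{it}z$. Applying the mean value inequality on these circles
to the entire function $Fe^{q/2}$, we get
\[
   |F(0)|^2\int_{\C^k}e^{A_J(z)}\,dz\le1 .
\]
The integral is $\pi^k/\prod(-a_i)$ if all $a_i$ are negative, and is
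infinite otherwise. Hence $|F(0)|^2\le\pi^{-k}\prod a_i^-$. But
$|F_m(0)|^2=m^{-k}|\inner{\alpha_m(p_m)}{v_{J_m}}|^2$, and $\prod a_i^-$
is continuous in $A$. This is a contradiction.
\end{proof}

We pass from twisted to untwisted coefficients by the following
\begin{fact}[\cite{J}, \cite{BJ}]\label{fact:twist}
Let $\hat M$ be a regular covering of a closed manifold with deck group
$G$. Let $G_1\supset G_2\supset\cdots$ be normal subgroups of finite
index with trivial intersection. Then every finite dimensional complex
representation $E$ of $G$ satisfies
\[
  \lim_{i\to\infty}\frac{\dim H^k(\hat M/G_i;E)}{[G:G_i]}
  =\dim E\cdot b_k^{(2)}(\hat M).
\]
\end{fact}
Indeed, the approximation theorem of Jaikin-Zapirain \cite{J} for
matrices over $\C[G]$ identifies the limit with the $E$-twisted
$L^2$-Betti number. By \cite{BJ}, this is $\dim E$ times the untwisted
one whenever $G$ is sofic, in particular when $G$ is residually finite.

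\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $G_i$ as in Fact~\ref{fact:twist} and set $M_i:=\hat M/G_i$. The
balls $B_p$ lift to embedded balls in $M_i$, so
Proposition~\ref{prop:local} holds on all $M_i$ with the same $m_0$. Let
$(\alpha_l)$ be an orthonormal basis of $\Z(M_i,E)$. Since $W$ is
irreducible, Schur's lemma gives
\[
  \sum_l|\alpha_l(p)|^2
  =\dim W\cdot\operatorname*{average}_J\
    \sum_l|\inner{\alpha_l(p)}{v_J}|^2 .
\]
The last sum is the maximum of $|\inner{\alpha(p)}{v_J}|^2$ over the unit
sphere of $\Z(M_i,E)$. The averages of $\prod a_i^-$ over the two
components of $\mathcal J_p$ agree, because $A_p$ is invariant under a
reflection. Integrating over $M_i$, we obtain for $m\ge m_0$
\[
  \dim\Z(M_i,E)\le[G:G_i]\,m^k\dim W
    \int_M\bigl((2\pi)^{-k}\delta_g+\epsilon\bigr)dv_g ,
\]
and the same bound holds for $E^*$. We apply Lemma~\ref{lem:bgg} to
$M_i$, and let $i\to\infty$ with $m$ fixed. By Fact~\ref{fact:twist},
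\[
  b_k^{(2)}(\hat M)\le\frac{2m^k\dim W}{\dim E}
    \int_M\bigl((2\pi)^{-k}\delta_g+\epsilon\bigr)dv_g .
\]
Weyl's dimension formula gives
\[
  \dim E=\prod_{0\le i<j\le k}\frac{2m+i+j}{i+j},\qquad
  \dim W=\prod_{0\le i<j\le k-1}\frac{2m+2+i+j}{i+j},
\]
and therefore
\[
  \lim_{m\to\infty}\frac{m^k\dim W}{(2\pi)^k\dim E}
  =\frac{(2k-1)!}{(4\pi)^k(k-1)!}=\frac1{|S^n|}.
\]
Letting $m\to\infty$ and then $\epsilon\to0$, we get the first inequality
in \eqref{eq:main}.

For every $J$, the arithmetic mean of $2a_1,\dots,2a_k$ is $S/(n(n-1))$.
The inequality of arithmetic and geometric means gives
\[
   \prod_i2a_i^-\le\left(\frac{S^-}{n(n-1)}\right)^k,
\]
which proves the second inequality.

Suppose that the outer terms are equal and positive. On the non-empty
open set $\{S<0\}$, we then have $2a_i(J)=S/(n(n-1))$ for all $i$ and
$J$. Any orthonormal pair has the form $(u,Ju)$ for some $J$, so all
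sectional curvatures equal $S/(n(n-1))$ there. By Schur's theorem, $S$ is
locally constant on $\{S<0\}$. This set is therefore closed, and equals
$M$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:schoen} and \ref{cor:sum}]
For Corollary~\ref{cor:schoen} we may pass to the orientation cover. The
group $\pi_1(X)$ is residually finite, and $L^2$-Betti numbers are
homotopy invariant. Moreover (see \cite{Lu}),
\[
   b_k^{(2)}(\tilde X)=(-1)^k\chi(X)=\frac{2\Vol(X)}{|S^n|}.
\]
So Theorem~\ref{thm:main} gives $\V(g)\ge\Vol(X)$. If $S\ge-n(n-1)$ and
$\Vol(g)=\Vol(X)$, then $S=-n(n-1)$ and $g$ has constant curvature $-1$.
Mostow's rigidity theorem shows that $(M,g)$ is isometric to $X$.

For Corollary~\ref{cor:sum}, take the covering with deck group
$\pi_1(X_1)*\dots*\pi_1(X_r)*\rho(\pi_1(N))$. It is developable, since
free products of residually finite groups are residually finite. As
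$2\le k\le n-2$, the Mayer-Vietoris sequence shows that its $k$-th
$L^2$-Betti number is the sum of those of the summands. It is thus at
least $\sum b^{(2)}_k(\tilde X_i)$.
\end{proof}

\section{The simplicial volume}\label{sec:simp}
We now prove Theorem~\ref{thm:gromov}. By the solution of the Yamabe
problem, there is a metric $g_0=u^{4/(n-2)}g$ of constant scalar
curvature $S_0$. H\"older's inequality gives
\[
  S_0\Vol(g_0)\ge\int_MSu^2dv_g
  \ge-\|S^-\|_{n/2}\Vol(g_0)^{(n-2)/n},
\]
so that $\V(g_0)\le\V(g)$. We may therefore assume that $S$ is constant.
We set $\Gamma:=\pi_1(M)$.

\begin{fact}[Gromov \cite{G1}]\label{fact:dual}
$\|M\|$ is the supremum of $|\inner z{[M]}|$ over all alternating
$\Gamma$-invariant cocycles $z:\Gamma^{n+1}\to[-1,1]$.
\end{fact}

\begin{fact}[Schoen-Yau \cite{SY}]\label{fact:sob}
Since $\tilde M$ is conformally immersed in $S^n$, it satisfies the
Sobolev inequality of $S^n$. That is, there is a constant $C$ depending
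only on $n$ such that
\[
  \|u\|^2_{2n/(n-2)}\le
  C\int_{\tilde M}\Bigl(|du|^2+\frac{n-2}{4(n-1)}Su^2\Bigr)
  \qquad\bigl(u\in C_c^\infty(\tilde M)\bigr).
\]
\end{fact}

The immersion also shows that $\tilde M$ is spin. On the sum of two
copies of the spinor bundle, an oriented orthonormal frame acts by
anticommuting self-adjoint involutions $e_1,\dots,e_n$, and there is a
parallel self-adjoint involution $\sigma$ anticommuting with all of them.
Set
\[
  D:=-i\sum_je_j\nabla_j,\qquad \kappa:=e_1\cdots e_n\sigma,\qquad
  K_\lambda:=2\lambda(D+\lambda\sigma)^{-1}\quad(\lambda>0).
\]
Then $D^2=\nabla^*\nabla+S/4$ and $(D+\lambda\sigma)^2=D^2+\lambda^2$.
Deck transformations lift to this bundle up to sign, and the lifts
commute with $D$, $\sigma$ and $\kappa$.

For an integral operator $B$ on $\tilde M$, let $[B]_p$ be the supremum
of the $L^p$-norms of $B(q,\cdot)$ and $B(\cdot,q)$ over $q\in\tilde M$.
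With $p'$ the conjugate exponent of $p$, Young's inequality says that
\begin{equation}\label{eq:young}
  [B_1B_2]_p\le[B_1]_{p_1}[B_2]_{p_2}\qquad(1/p'=1/p_1'+1/p_2').
\end{equation}

\begin{lem}\label{lem:kernel}
If $\lambda^2>S^-$ and $1<p<n/(n-1)$, then
$[K_\lambda]_p\le C\lambda^{n/p'}$, where $C$ depends only on $n$ and
$p$.
\end{lem}

\begin{proof}
Let $L$ be the operator $-\Delta+\max(S,0)/4$ on functions.
Fact~\ref{fact:sob} gives $\|u\|_{2n/(n-2)}^2\le C\inner{Lu}u$, which
implies $\|e^{-tL}\|_{1\to p}\le Ct^{-n/(2p')}$ (see \cite{Da}). By
Kato's domination \cite{HSU} we have
$|e^{-t\nabla^*\nabla}\psi|\le e^{t\Delta}|\psi|$. Hence
\begin{equation}\label{eq:heat}
   \|e^{-tD^2}\|_{1\to p}\le Ct^{-n/(2p')}e^{\lambda^2t/4}.
\end{equation}

Next we use an argument of Stein, as in \cite{CD}. Let $\psi$ be smooth
with compact support, and set $\psi_t:=e^{-t\nabla^*\nabla}\psi$. Since
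$p<2$ and $|d|\psi_t||\le|\nabla\psi_t|$, integration by parts gives
\[
  p(p-1)\int_0^t\!\int|\psi_s|^{p-2}|\nabla\psi_s|^2\,dv\,ds
  \le\|\psi\|_p^p .
\]
(To justify this, differentiate the integral of
$(|\psi_s|^2+\epsilon)^{p/2}-\epsilon^{p/2}$ and let $\epsilon\to0$. The
heat kernel has Gaussian decay, since $\tilde M$ has bounded geometry.)
For some $s\in(0,t)$, H\"older's inequality then gives
$\|\nabla\psi_s\|_p\le Ct^{-1/2}\|\psi\|_p$. The semigroup is a
contraction on $L^p$ and commutes with $D$. So
$\|D\psi_t\|_p\le Ct^{-1/2}\|\psi\|_p$.

Combining this with \eqref{eq:heat}, each at time $t/2$, we get
\[
  \|(D+\lambda\sigma)e^{-tD^2}\|_{1\to p}
  \le C(t^{-1/2}+\lambda)\,t^{-n/(2p')}e^{\lambda^2t/4}.
\]
Now integrate this bound in
\begin{equation}\label{eq:K}
  K_\lambda=2\lambda\int_0^\infty
     e^{-\lambda^2t}(D+\lambda\sigma)e^{-tD^2}\,dt .
\end{equation}
The integral converges because $p'>n$, and gives
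$\|K_\lambda\|_{1\to p}\le C\lambda^{n/p'}$. Since $K_\lambda$ is
self-adjoint, the assertion follows.
\end{proof}

Fix a cocycle $z$ as in Fact~\ref{fact:dual}. Take a smooth compactly
supported $\chi\ge0$ on $\tilde M$ whose translates $\chi_a$
($a\in\Gamma$) sum to $1$, and set
\[
  c(q_0,\dots,q_n):=\sum z(a_0,\dots,a_n)\,
     \chi_{a_0}(q_0)\cdots\chi_{a_n}(q_n).
\]
This is an invariant alternating cocycle with bounded derivatives, and
$|c|\le1$. The class of $z$ is represented on $M$ by the form
\[
  \Omega:=\sum z(a_0,\dots,a_n)\,
     \chi_{a_0}\,d\chi_{a_1}\wedge\dots\wedge d\chi_{a_n}.
\]
Let $\mathcal B$ be the space of integral operators which commute with
the lifted deck transformations and have $[B]_p<\infty$ for all
$1<p\le(n+1)/n$. It is an algebra by \eqref{eq:young}. For
$B_j\in\mathcal B$ we set
\[
  \tau(B_0,\dots,B_n):=\int_{\tilde M^{n+1}/\Gamma}
   \tr\bigl(\kappa B_0(q_0,q_1)\cdots B_n(q_n,q_0)\bigr)\,
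   c(q_0,\dots,q_n).
\]
The signs of the lifts cancel, so the integrand is $\Gamma$-invariant.
Applying \eqref{eq:young} to the norms of the kernels, we have
\begin{equation}\label{eq:tau}
  |\tau(B_0,\dots,B_n)|\le C\Vol(g)\prod_j[B_j]_{(n+1)/n},
\end{equation}
where $C$ depends only on $n$.

\begin{lem}\label{lem:index}
There is a constant $c_n\ne0$, depending only on $n$, such that
$\tau(K_\lambda,\dots,K_\lambda)=c_n\inner z{[M]}$ whenever
$\lambda^2>S^-$.
\end{lem}

\begin{proof}
We first show that the left side does not depend on $\lambda$. Adjoin $1$
and $\sigma$ to $\mathcal B$, and let $\tau$ vanish when one of its
arguments is $1$ or $\sigma$. This agrees with the formula for $\tau$,
since $c$ vanishes when two points coincide. Write
$B^\kappa:=\kappa^{-1}B\kappa$. As $c$ is alternating and $\delta c=0$,
we have
\begin{gather*}
  \tau(B_0,\dots,B_n)=(-1)^n\tau(B_n^\kappa,B_0,\dots,B_{n-1}),\\
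  \sum_{j=0}^n(-1)^j\tau(B_0,\dots,B_jB_{j+1},\dots,B_{n+1})
   =(-1)^n\tau(B_{n+1}^\kappa B_0,B_1,\dots,B_n).
\end{gather*}
The integrals over $n+2$ points in the second identity converge
absolutely, by \eqref{eq:young} with exponent $(n+2)/(n+1)$.

Set $\Phi:=K_\lambda-\sigma$. From
$K_\lambda\sigma+\sigma K_\lambda=K_\lambda^2$ we get $\Phi^2=1$, and
also $\Phi^\kappa=(-1)^n\Phi$. By the resolvent identity,
Lemma~\ref{lem:kernel} and \eqref{eq:young}, the map
$\lambda\mapsto K_\lambda$ is differentiable in each norm of
$\mathcal B$. The derivative $\dot\Phi$ anticommutes with $\Phi$. The
first identity shows that the derivative of
$\tau(K_\lambda,\dots,K_\lambda)=\tau(\Phi,\dots,\Phi)$ is
$(n+1)\tau(\dot\Phi,\Phi,\dots,\Phi)$. The second, applied to
$(\dot\Phi\Phi,\Phi,\dots,\Phi)$, gives
\[
  \tau(\dot\Phi,\Phi,\dots,\Phi)
  =\tau(\Phi\dot\Phi\Phi,\Phi,\dots,\Phi)
  =-\tau(\dot\Phi,\Phi,\dots,\Phi).
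\]
So the derivative vanishes.

Now let $\lambda\to\infty$. We insert into \eqref{eq:K} the Gaussian
bounds and the small time asymptotics of the heat kernel on the fixed
manifold $\tilde M$. Writing $s$ for $\lambda$ times the distance from
$q$ to $q'$, we get
\[
   |K_\lambda(q,q')|\le C(g)\,\lambda^ns^{1-n}e^{-s/2}.
\]
In normal coordinates rescaled by $\lambda$, the kernel
$\lambda^{-n}K_\lambda$ converges off the diagonal to the convolution
kernel $K$ on $\R^n$ with Fourier transform
\[
  \hat K(\xi)=\frac{2(\xi+\sigma)}{1+|\xi|^2},\qquad
  \xi=\sum\xi_je_j .
\]
The function $c$ vanishes whenever $q_j=q_0$. So for
$q_j=\exp_{q_0}(v_j/\lambda)$, the number $\lambda^nc$ is bounded by
$C\prod|v_j|$ and converges to $\Omega(v_1,\dots,v_n)/n!$. Points at
distance more than the injectivity radius from $q_0$ contribute an
exponentially small amount. By dominated convergence, the limit is
$c_n\int_M\Omega$, where
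\[
  c_n=\frac1{n!}\int_{(\R^n)^n}
   \tr\bigl(\kappa K(-v_1)K(v_1-v_2)\cdots K(v_n)\bigr)
   \det(v_1,\dots,v_n).
\]
By the Fourier transform, $c_n$ is a non-zero multiple of
$\int_{\R^n}\tr(\kappa\hat K\,(d\hat K)^n)$. Here $\hat K=\sigma+\nu$,
where $\nu$ is the inverse stereographic projection onto the unit sphere
in the span of $e_1,\dots,e_n,\sigma$. The integrand is therefore a
non-zero constant times
\[
  \det(\sigma+\nu,\partial_1\nu,\dots,\partial_n\nu)
  =(1+\inner\sigma\nu)\det(\nu,\partial_1\nu,\dots,\partial_n\nu),
\]
which is real and never vanishes. Hence $c_n\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gromov}]
Combine Lemma~\ref{lem:index}, \eqref{eq:tau} and Lemma~\ref{lem:kernel}
with $p'=n+1$. This gives $|\inner z{[M]}|\le C\lambda^n\Vol(g)$ for all
$\lambda^2>S^-$, where $C$ depends only on $n$. Let $\lambda^2\to S^-$
and apply Fact~\ref{fact:dual}.
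\end{proof}

\begin{rmk}
Conformal flatness was used in this section only through the spin
structure of $\tilde M$ and Fact~\ref{fact:sob}. The proof applies to any
closed manifold whose universal cover is spin and satisfies that Sobolev
inequality, with a constant depending on the Sobolev constant.
\end{rmk}

\section{The frontal in $H^{n+1}$}\label{sec:frontal}
Finally, suppose that the developing map is injective. We identify
$\tilde M$ with a domain in $S^n$. Then $\Gamma=\pi_1(M)$ acts properly
discontinuously on $H^{n+1}\cup\tilde M$. Passing to a finite cover,
which does not affect Theorem~\ref{thm:frontal}, we may assume by
Selberg's lemma that $\Gamma$ is torsion free. Then $M$ is a boundary at
infinity of $N:=H^{n+1}/\Gamma$. The map
\[
   f:=\tfrac12x-y:\tilde M\longrightarrow H^{n+1}
\]
is the frontal which \cite{LUY} associates with the metric $g/2$. It may
have singular points, but the following argument of
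Alexandrov-Bakelman-Pucci type uses only a part of it.

\begin{lem}\label{lem:abp}
Suppose $S\ge-n(n-1)$. Let $M'\subset N$ be a hypersurface parallel to
$M$ at infinity. Then every smooth closed $n$-form $\beta$ on $N$
satisfies $|\int_{M'}\beta|\le\sup|\beta|\cdot\Vol(g)$.
\end{lem}

\begin{proof}
Let $\mathcal U\subset H^{n+1}$ be the union of the open horoballs
$\{q\,;\,-\inner q{x(p)}<1\}$ over $p\in\tilde M$. For $p$ in a compact
set, the closed horoballs and their centers form a compact subset of
$H^{n+1}\cup\tilde M$. Hence $(\mathcal U/\Gamma)\cup M$ is a relatively
compact neighborhood of $M$ in $N\cup M$. Moreover, for each
$q\in\partial\mathcal U$ the function $-\inner qx$ attains its minimum
$1$ at some point $p$.

At $p$ we have $\inner q{dx}=0$, $\inner qx=-1$ and $\inner qq=-1$, which
force $q=f(p)$. By \eqref{eq:str}, the Hessian of $-\inner qx$ at $p$ is
$\frac12g-A$, so this form is non-negative. Also
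$df=dx\circ(\frac12-\hat A)$. The area formula and the inequality of
arithmetic and geometric means give
\[
  \mathcal H^n(\partial\mathcal U/\Gamma)
  \le\int_{\{A\le g/2\}}\det\bigl(\tfrac12-\hat A\bigr)
  \le\int_{\{A\le g/2\}}\left(\frac12-\frac S{2n(n-1)}\right)^n
  \le\Vol(g).
\]
In particular $\mathcal U/\Gamma$ has locally finite perimeter. Take $M'$
close to $M$, and apply Stokes' theorem to the region between $M'$ and
$\partial\mathcal U/\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:frontal}]
We use the barycenter method of \cite{BCG2}. Let $h:H^{n+1}\to H^n$ be a
continuous map, equivariant under the homomorphism $\Gamma\to\pi_1(X)$
induced by the given map. Let $\nu_o$ be the visual measure of
$o\in H^n$, and fix $s>n$. For $q\in H^{n+1}$, let $F(q)\in H^n$ be the
barycenter of the probability measure
\[
  \mu_q:=\mathrm{const}\cdot\int_{H^{n+1}}
     e^{-s\operatorname{dist}(q,z)}\,\nu_{h(z)}\,dz .
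\]
It is characterized by $\int (db_\theta)_{F(q)}\,d\mu_q(\theta)=0$, where
the $b_\theta$ are the Busemann functions. This defines a $C^1$-map
$F:N\to X$ whose restriction to $M'$ has degree $d$.

Set $\Theta:=\int db_\theta\otimes db_\theta\,d\mu_q$ at $F(q)$, so that
$\tr\Theta=1$. By rotational symmetry about $q$, the square of the
derivative of $\operatorname{dist}(q,z)$ in a direction $v$ has mean
$|v|^2/(n+1)$. Differentiating the barycenter equation and using the
Cauchy-Schwarz inequality, we get
\[
  |\inner{(1-\Theta)dF(v)}u|
  \le\frac s{\sqrt{n+1}}\inner{\Theta u}u^{1/2}|v| .
\]
For $n\ge3$, one has
$(\det\Theta)^{1/2}/\det(1-\Theta)\le(\sqrt n/(n-1))^n$ by \cite{BCG2}.
So the pull-back $\beta$ of the volume form of $X$ satisfies
\[
  |\beta|\le\left(\frac{s\sqrt n}{(n-1)\sqrt{n+1}}\right)^n .
\]
Approximate $F$ by smooth maps in $C^1$, apply Lemma~\ref{lem:abp}, and
let $s\to n$. This gives $|d|\Vol(X)\le\theta_n^{-1}\Vol(g)$. The number
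$\theta_n=(1-1/n)^{n/2}(1-1/n^2)^{n/2}$ increases with $n$, and
$\theta_3=(16/27)^{3/2}>0.45$.
\end{proof}

\end{document}
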